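# Item Prices for Many Subadditive Buyers and Applications to Revenue Maximization

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a seller who offers $m$ items to $n$ buyers with independent subadditive valuations. We show that one list of item prices, the same for all buyers and never updated, secures a $1/6-\epsilon$ fraction of the optimal welfare, provided that requests are *rationed at random*. A buyer pays the listed prices for the set she requests and receives a random subset of it, at publicly known odds. The mechanism is truthful in dominant strategies, and the list can be drawn so that the guarantee holds for every arrival order. The best published guarantee for item prices loses a factor of $O(\log\log m)$.

We then turn to revenue. If valuations are subadditive over independent items, the better of ordinary sequential item pricing and rationed item pricing with entry fees earns at least $1/120$ of the optimal Bayesian revenue. Both results also hold for a mechanism without rationing, in which the item prices are kept secret and buyers bid against them.

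## 1 Introduction

A seller has $m$ distinct items, and her buyers have private values for sets of items. With one buyer whose valuation is subadditive over independent items, Rubinstein and Weinberg [RW15] proved that item prices or a single bundle price earn a constant fraction of the optimal revenue. They asked for an extension to many buyers. For XOS valuations, Cai and Zhao [CZ17] gave one that uses item prices and entry fees. It rests on a theorem of Feldman, Gravin and Lucier [FGL15]: static, anonymous item prices obtain half of the optimal welfare from XOS buyers.

As [RW15] points out, what is missing for subadditive buyers is an analogue of this welfare theorem. Dütting, Kesselheim and Lucier [DKL20] obtained one with a loss of $O(\log\log m)$, for welfare and for revenue. The published constant-factor results give up either item prices or dominant strategies. They reprice every bundle for every buyer [CC23, KMRS26], or they rely on a Bayes–Nash equilibrium [CCW23].

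We show that both can be kept if the seller may use lotteries. A buyer requests a set, pays the sum of its listed prices, and receives a random part of it. She sees the earlier requests and knows the rationing rule, but she does not see the seller's coins or the earlier deliveries.

**Informal Theorem 1.** *For independent subadditive buyers, static anonymous item prices with random rationing obtain a $1/6-\epsilon$ fraction of the optimal welfare, in dominant strategies.*

**Informal Theorem 2.** *If the valuations are also subadditive over independent items, then either rationed item pricing with entry fees or ordinary sequential item pricing earns $1/120$ of the optimal Bayesian revenue.*

### 1.1 Challenges of Subadditive Valuations

The XOS argument prices items by additive functions that support the buyers' valuations. Subadditive valuations have no such support, and removing a few items can destroy most of a set's value.

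Correa and Cristi [CC23] overcame this for algorithms. They give each item a random threshold and each buyer a vector of scores, and compare the real market with simulated copies of it. The comparison needs demand to be independent of the thresholds. A selfish buyer who sees what is on the shelf breaks this independence, because the shelf depends on the thresholds.

Hiding everything from the buyers restores independence but gives only Bayesian incentives. For dominant strategies, each buyer's choice must be optimal given the others' reports. Requests then react to earlier requests and become correlated in ways that item prices cannot control.

### 1.2 Techniques

**Rationing.** Our starting point is that only the first kind of dependence matters. Requests may depend on one another arbitrarily, as long as they are independent of the seller's coins and each item is requested less than once in expectation. We therefore show buyers the earlier requests and hide the coins.

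**Clearing the market.** The condition on the number of requests involves $m$ expectations, so $m$ prices can enforce it. The rationing rule simulates the requests, and the requests respond to the rule. One fixed-point argument settles both. Payments for requests then cover exactly the cost of the deviation used in the analysis.

**From surplus to revenue.** A buyer's surplus from such an offer is again subadditive over independent items, so an entry fee extracts a constant part of it. A version of the approximate marginal mechanism lemma of [RW15] bounds the remaining revenue by single-item sales.

### 1.3 Connection to Secret Prices

The same idea gives a mechanism whose lottery is easier to describe. The seller simulates the market once and uses the highest simulated bid on each item as a secret price. Each real buyer submits and pays one bid per item, and receives the unsold items on which she beats the secret price. Section 5 proves the same two guarantees for this mechanism.

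### 1.4 Discussion, Related Work and Open Problems

Several ingredients come from earlier work. Thresholds drawn from a simulated market, the factor-six symmetry argument, and a fixed point in which scores are charged like all-pay bids are due to Correa and Cristi [CC23]. Imitating the competition goes back to Feldman, Fu, Gravin and Lucier [FFGL13]. The recursive scores of Section 3.1 are those of MacRury et al. [MNP+26], who use them for independent requests. The price player is that of Arrow and Debreu [AD54]. The revenue analysis follows the core–tail method [LY13, BILW14, RW15], with allocation-dependent cutoffs as in [CM16, CZ17] and the favorite-item split of [CDW16].

What is new is that the scores tolerate adaptively chosen requests, and that this lets selfish buyers generate the requests themselves at fixed item prices.

The results have limits.

- They do not settle whether item prices with *sure* delivery give a constant factor, which [KMRS26] lists as open.
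- Truthfulness is in expectation, for risk-neutral buyers, and the seller breaks ties among a buyer's optimal requests.
- The prices come from a fixed-point theorem. We give no efficient algorithm for finding them.
- Dynamic bundle prices achieve the better welfare ratio $1/4$ [KMRS26]. We do not know whether rationed item prices can match it.

## 2 Preliminaries

There are $n$ buyers and a set $M$ of $m$ items. Valuations are monotone and subadditive, with $v(\emptyset)=0$. Buyer $i$ draws $v_i$ independently from a known distribution $D_i$ of finite support. Buyers are quasi-linear and risk-neutral. They arrive one at a time, in an order independent of their valuations.

A mechanism is *DSIC* if, for all reports of the others, truthful reporting maximizes a buyer's expected utility over the mechanism's coins. It is *BIC* if this holds in expectation over the others' truthful reports.

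### 2.1 Valuations and mechanisms

The next assumption is needed only for revenue.

**Definition 2.1 ([RW15]).** A random valuation $v$ is *subadditive over independent items* if there are independent signals $(x_j)_{j\in M}$ such that, for each $S$, the value $v(S)$ is determined by $(x_j)_{j\in S}$.

A *history* is a sequence $h=(S_1,\dots,S_{t-1})$ of sets requested by the first $t-1$ buyers, where $t\le n$.

**Definition 2.2.** A *rationed item pricing* consists of prices $p\in\mathbb R_{\ge0}^M$, hidden coins $\omega$ with a public distribution, and a set $\Phi(h,\omega)\subseteq M$ for every history $h$. A buyer who arrives at history $h$ requests a set $S$, pays $p(S)=\sum_{j\in S}p_j$, and receives $S\cap\Phi(h,\omega)$. The rule $\Phi$ must never deliver an item twice. In a *rationed two-part tariff*, buyer $i$ also pays an entry fee $e_i(h)\ge0$ if $S\neq\emptyset$.

In the direct version, each buyer reports a valuation and the mechanism places a utility-maximizing request for her. Ties are broken by a fixed, possibly random, rule that does not use $\omega$.

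**Lemma 2.3.** *Every rationed two-part tariff is DSIC, and truthful buyers have nonnegative expected utility.*

*Proof.* Fix the others' reports. The history $h$ that buyer $i$ meets is independent of $\omega$ and of her report, and later requests do not affect her. Given $h$, her report only selects a request, and the truthful report selects a best one. The empty request gives utility zero. ∎

One can also ensure that no truthful buyer ever pays more than her realized value. Replace a payment $c$ by $c\cdot v(T)/\mathbb E_\omega[v(T)]$, where $v$ is the report and $T$ is the delivered set (with $0/0=0$). Expected payments, and hence incentives, are unchanged.

### 2.2 Notation

- $\mathrm{OPT}$ is the expected optimal welfare.
- $\mathrm{Rev}$ is the optimal revenue of a BIC, interim individually rational mechanism.
- $\mathrm{TRev}$ is the optimal revenue of a rationed two-part tariff, for the arrival order $1,\dots,n$.
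- $\mathrm{SRev}$ is the optimal revenue from offering the unsold items to the buyers in that order, at personalized item prices with sure delivery and with ties broken in the seller's favor.
- $h_i$ is the history that buyer $i$ meets.
- $\Pi$ is the expected total payment for items, excluding entry fees.
- $u(w,h)=\max_{S\subseteq M}\{\mathbb E_\omega[w(S\cap\Phi(h,\omega))]-p(S)\}$ is the surplus of valuation $w$ before any fee. It is nonnegative.

A family of random pairs $(w_i,A_i)_{i\le n}$, each consisting of a valuation and a set, is *ex-ante feasible* if $\sum_i\Pr[j\in A_i]\le1$ for every item $j$.

We use the following inequality, which also underlies the concentration bound in [RW15].

**Theorem 2.4 (Talagrand [Tal95, Theorem 3.1.1], with two points).** *Let $x$ have independent coordinates, and let $\mathcal A$ be a set of outcomes of positive probability. Let $d(x)$ be the minimum over $y,y'\in\mathcal A$ of the number of coordinates $j$ with $x_j\notin\{y_j,y'_j\}$. Then $\mathbb E[2^{d(x)}]\le\Pr[\mathcal A]^{-2}$.*

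## 3 Main Result: Constant-factor welfare from item prices

**Theorem 3.1.** *Let the buyers have independent subadditive valuations, and let $\epsilon>0$.*

*(a) For any known distribution of the arrival order, and in particular for any fixed order, some rationed item pricing has expected welfare at least $(1/6-\epsilon)\mathrm{OPT}$.*

*(b) Some distribution over rationed item pricings, whose draw is announced at the start, achieves this guarantee for every arrival order.*

#### Proof outline

Section 3.1 builds a rationing rule from an arbitrary distribution $\mu$ of request sequences. Section 3.2 finds prices and a $\mu$ such that the buyers' optimal requests have distribution $\mu$. It allows entry fees, so that Section 4 can reuse it. Section 3.3 adds up surplus and payments.

### 3.1 The Rationing Rule

Let $\mu$ be any distribution of sequences $(S_1,\dots,S_n)$ of subsets of $M$. The *load* of item $j$ is $\sum_t\Pr_\mu[j\in S_t]$.

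We define distributions $H_d$ on $\{0,\dots,d\}^M$. The distribution $H_0$ is concentrated on the zero vector. To sample $X\sim H_{d+1}$, draw $(S_1,\dots,S_n)\sim\mu$ and, independently, i.i.d. vectors $Y_1,\dots,Y_n\sim H_d$. Then set
$$X_j=\max\{1+Y_{tj}: j\in S_t\},\qquad\text{with }\max\emptyset=0. \tag{1}$$

Fix an integer $N\ge1$. The coins $\omega$ consist of a threshold vector $P\sim H_N$ and score vectors $B_t=1+Y_t$ with $Y_t\sim H_{N-1}$, for $t=1,\dots,n$, all independent. For $h=(S_1,\dots,S_{t-1})$, let
$$\Phi(h,\omega)=\{j:\ B_{tj}>P_j,\ \text{ and } B_{sj}\le P_j\text{ for all }s<t\text{ with }j\in S_s\}.$$
Each item thus goes to the first requester whose score beats its threshold, and is delivered at most once. The rule depends only on $\mu$ and $N$, and the distribution of $\omega$ is continuous in $\mu$.

**Lemma 3.2.** *Let $X\sim H_N$.*

*(a) The coordinatewise minimum $\min(X,N-1)$ has distribution $H_{N-1}$.*

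*(b) If every load is at most $\ell$, then $\Pr[X_j=N]\le\ell^N$ for every $j$.*

*Proof.* Part (a) is trivial for $N=1$. For $N\ge2$, truncating (1) at $N-1$ is the same as truncating each $Y_t$ at $N-2$, so the claim follows by induction.

For (b), let $g_d$ be the probability under $H_d$ that coordinate $j$ equals $d$. Then $g_0=1$. A union bound in (1) gives $g_{d+1}\le\sum_t\Pr_\mu[j\in S_t]\,g_d\le\ell g_d$. ∎

The next lemma is the symmetry argument of [CC23, MNP+26].

**Lemma 3.3.** *Let $X,Y,Z$ be i.i.d. random vectors in $\mathbb R^M$, and let $K=\{j:X_j\ge Y_j\ge Z_j\}$. Let $G$ be an event invariant under permuting the three vectors. For every valuation $w$ and set $S$,*
$$\mathbb E[w(S\cap K)\mathbf 1_G]\ge\Pr[G]\,w(S)/6.$$

*Proof.* The six permutations of $(X,Y,Z)$ give six versions of $K$, which together cover $M$. By subadditivity, the corresponding values $w(S\cap K)$ sum to at least $w(S)$. After multiplication by $\mathbf 1_G$, the six terms have equal expectations. ∎

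**Proposition 3.4 ("Rationing").** *Suppose that the actual request sequence has distribution $\mu$, and that every load is at most $\ell$. Let $h$ be a prefix of this sequence, of possibly random length less than $n$. Suppose that the sequence and the length are jointly independent of $\omega$. Then for every fixed valuation $w$ and set $S$,*
$$\mathbb E[w(S\cap\Phi(h,\omega))]\ge\frac{1-3m\ell^N}{6}\,w(S).$$

No independence among the requests is assumed.

*Proof.* Let $W_j=\max\{B_{sj}:j\in S_s\}$, where the maximum ranges over the entire sequence. The requests are independent of the scores, so $W\sim H_N$ by (1). Also, $W$ is independent of $P$.

Draw a fresh $X\sim H_N$ and put $B'=\min(1+X,N)$. By Lemma 3.2(a), $B'$ is distributed as a score vector. Let $t-1$ be the length of $h$. Replacing $B_t$ by $B'$ in the definition of $\Phi(h,\omega)$ does not change the distribution of this set. The resulting set contains $\{j:B'_j>P_j\ge W_j\}$.

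Let $G$ be the event that all coordinates of $X$, $P$ and $W$ are less than $N$. On $G$ we have $B'=1+X$, so the set contains $\{j:X_j\ge P_j\ge W_j\}$. The vectors $X,P,W$ are i.i.d., and $\Pr[G]\ge1-3m\ell^N$ by Lemma 3.2(b). Now apply Lemma 3.3. ∎

### 3.2 Clearing the Market

Fix $\epsilon\in(0,1)$. Put $\ell=1-\epsilon/2$, and choose $N$ with $3m\ell^N\le\epsilon/2$. A pair $(\mu,p)$ now specifies a rationed item pricing. A *fee rule* assigns to each buyer $i$ and history $h$ a fee $e_i(h)\ge0$ that is a continuous function of $(\mu,p)$.

**Proposition 3.5 ("Market Clearing").** *For any distribution of the arrival order and any fee rule, there are $\mu$, $p$ and a tie-breaking rule with the following property. For every ex-ante feasible family $(w_i,A_i)$ drawn independently of the run of the mechanism,*
$$\sum_i\mathbb E[u(w_i,h_i)]+\Pi\ \ge\ \frac{1-\epsilon}{6}\sum_i\mathbb E[w_i(A_i)]. \tag{2}$$

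*Proof.* A *profile* $\sigma$ specifies a distribution over requests for every buyer, every valuation in her support, and every history. It induces a distribution $\mu(\sigma)$ of request sequences, with loads $L_j(\sigma)$. Both are continuous in $\sigma$.

Let $V$ exceed every possible value $v_i(M)$. Map each pair $(\sigma,p)$ with $p\in[0,V]^M$ to the set of pairs $(\sigma',p')$ satisfying two conditions.

1. For every $i,v,h$, the profile $\sigma'$ uses only requests $S$ that maximize
$$\mathbb E_\omega[v(S\cap\Phi(h,\omega))]-p(S)-e_i(h)\mathbf 1[S\ne\emptyset],$$
where the rationing rule and the fees are those of $(\mu(\sigma),p)$.
2. The vector $p'$ maximizes $\sum_jp'_j(L_j(\sigma)-\ell)$ over $[0,V]^M$.

The domain is compact, convex and finite-dimensional. All objectives are continuous, so the correspondence has a closed graph and nonempty convex values. Kakutani's theorem gives a fixed point $(\sigma,p)$. We take $\mu=\mu(\sigma)$ and break ties according to $\sigma$. Truthful buyers then generate requests with distribution $\mu$, independently of $\omega$.

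If $L_j>\ell$, then $p_j=V$. Every request containing $j$ then has negative utility, so $L_j=0$, a contradiction. If $L_j<\ell$, then $p_j=0$. Hence every load is at most $\ell$, and
$$\Pi=\sum_jp_jL_j=\ell\sum_jp_j.$$

The surplus $u(w_i,h_i)$ is at least the surplus from requesting $A_i$ with probability $\ell$ and nothing otherwise. The pair $(w_i,A_i)$ is independent of the run, so Proposition 3.4 gives
$$\mathbb E[u(w_i,h_i)]\ge\ell\left(\frac{1-\epsilon/2}{6}\,\mathbb E[w_i(A_i)]-\mathbb E[p(A_i)]\right).$$
By ex-ante feasibility, $\ell\sum_i\mathbb E[p(A_i)]\le\ell\sum_jp_j=\Pi$. Summing over $i$ and using $(1-\epsilon/2)^2\ge1-\epsilon$ proves (2). ∎

### 3.3 Welfare

*Proof of Theorem 3.1.* We may assume $\epsilon<1$ and $\mathrm{OPT}>0$.

For (a), apply Proposition 3.5 with zero fees. Let $(w_1,\dots,w_n)$ be a fresh valuation profile, and let $(A_1,\dots,A_n)$ be an optimal allocation for it. Since $v_i$ is independent of $h_i$, we have $\mathbb E[u(v_i,h_i)]=\mathbb E[u(w_i,h_i)]$. Welfare equals utility plus payments, so it is the left side of (2). The right side is $(1-\epsilon)\mathrm{OPT}/6$.

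For (b), associate with each finite mixture of rationed item pricings its vector of expected welfares, one coordinate per arrival order. These vectors form a convex set. Suppose that none has all coordinates at least $(1/6-\epsilon)\mathrm{OPT}$. A separating hyperplane then gives a distribution over arrival orders under which every rationed item pricing has welfare at most $(1/6-\epsilon)\mathrm{OPT}$. This contradicts (a) applied with $\epsilon/2$. ∎

The proof of (a) uses only ex-ante feasibility. The theorem therefore also holds against the ex-ante configuration LP.

## 4 Item Prices and Revenue

**Theorem 4.1.** *If each $D_i$ is subadditive over independent items, then*
$$\mathrm{Rev}\le50\,\mathrm{TRev}+70\,\mathrm{SRev}.$$

#### Proof outline

We split the optimal revenue into a core, consisting of low-value items, and a quantity $R$ that measures single-item sales. Entry fees recover the core, and ordinary item prices recover $R$.

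### 4.1 Approximate Core Decomposition

Fix an optimal BIC mechanism. Let $A_i$ be the set it gives to buyer $i$, and put $q_{ij}=\Pr[j\in A_i]$. Then $\sum_iq_{ij}\le1$. Write $v_{ij}=v_i(\{j\})$.

For each buyer $i$ we choose a cutoff $\tau_i\ge0$ and a number $s_i\in[0,1]$, and set
$$t_{ij}=\min\{q_{ij}/4,\ \Pr[v_{ij}>\tau_i]+s_i\Pr[v_{ij}=\tau_i]\}.$$
To choose them, lower $\tau_i$ from above all values to zero, raising $s_i$ from $0$ to $1$ at each atom. The sum $\sum_jt_{ij}$ grows continuously from zero. Stop when it reaches $1/2$, or at $\tau_i=0$ if it never does. Then
$$\sum_jt_{ij}\le\tfrac12,\qquad\sum_it_{ij}\le\tfrac14, \tag{3}$$
and the first inequality is an equality whenever $\tau_i>0$.

Let $E_{ij}$ be the event that $v_{ij}$ lies in the top $t_{ij}$ fraction of its distribution, with atoms split by independent coins. We then say that $j$ is in buyer $i$'s *tail*. Define
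$$R_{ij}=\max_{r\ge0}\ r\cdot\min\{t_{ij},\Pr[v_{ij}\ge r]\}=\max_{r\ge0}\ r\Pr[E_{ij}\text{ and }v_{ij}\ge r],\qquad R=\sum_{i,j}R_{ij}.$$
Finally, let
$$\hat v_i(S)=v_i(\{j\in S:v_{ij}\le\tau_i\}),\qquad\mathrm{Core}=\sum_i\mathbb E[\hat v_i(A_i)].$$
The valuation $\hat v_i$ is subadditive over independent items and gives each single item value at most $\tau_i$.

**Lemma 4.2.** *(a) $\sum_i\tau_i\le2R$.*

*(b) Almost surely, if $j$ is not in buyer $i$'s tail and $v_{ij}>\tau_i$, then $q_{ij}v_{ij}\le4R_{ij}$.*

*Proof.* Since $t_{ij}\le\Pr[v_{ij}\ge\tau_i]$, we have $R_{ij}\ge\tau_it_{ij}$. If $\tau_i>0$, summing over $j$ gives $\sum_jR_{ij}\ge\tau_i/2$. This proves (a).

For (b), suppose that a value $r>\tau_i$ occurs outside $E_{ij}$ with positive probability. Then $t_{ij}<\Pr[v_{ij}\ge r]\le\Pr[v_{ij}>\tau_i]$. This forces $t_{ij}=q_{ij}/4$, and so $R_{ij}\ge rq_{ij}/4$. ∎

The next proof adapts the discount argument of [RW15]. Its error term refers to the buyer's own allocation rather than to the grand bundle.

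**Lemma 4.3 ("Approximate Core Decomposition").** $\mathrm{Rev}\le1.2\,\mathrm{Core}+11.4\,R$.

*Proof.* Fix a buyer and drop her index. At the interim stage she faces a finite menu, and type $v$ chooses a lottery $\phi_v$ at price $\pi_v$. We may assume that all prices are nonnegative. If the lowest is negative, raise all of them by its absolute value, which preserves her choices and individual rationality. Add the empty option at price zero. Write $\phi(j)$ for the probability that lottery $\phi$ contains $j$.

Consider an auxiliary buyer who values only item $j$, at $y$, and faces this menu with all prices divided by $6$. Let $(\phi',\pi')$ be her choice, where $\pi'=\pi^j(y)$ is the undiscounted price. These choices form a truthful, individually rational single-item mechanism. A posted price is optimal for a single item [Mye81]. Applying this to $v_j$ conditioned on $E_j$ gives
$$\mathbb E[\pi^j(v_j)\mathbf 1_{E_j}]\le6R_j. \tag{4}$$

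Suppose that the real buyer's tail is nonempty. Let $j^*$ be a most valuable item in it, and put $y=v_{j^*}$ and $\delta=\mathbb E_{A\sim\phi_v}[v(A\setminus\{j^*\})]$. Let $(\phi',\pi')$ be the auxiliary choice for $(j^*,y)$. Subadditivity, the real buyer's optimality, and monotonicity give
$$y\phi_v(j^*)+\delta-\pi_v\ \ge\ y\phi'(j^*)-\pi'.$$
The auxiliary buyer's optimality gives
$$y\phi'(j^*)-\pi'/6\ \ge\ y\phi_v(j^*)-\pi_v/6.$$
Adding the two inequalities yields $\pi_v\le\pi'+1.2\,\delta$.

If the tail is empty, put $\delta=\mathbb E_{A\sim\phi_v}[v(A)]$. Individual rationality gives $\pi_v\le\delta$. Together with (4), the two cases give
$$\mathbb E[\pi_v]\le6\sum_jR_j+1.2\,\mathbb E[\delta]. \tag{5}$$

To bound $\mathbb E[\delta]$, divide the items of $A$ other than $j^*$ into three groups and use subadditivity.

- Items with $v_j\le\tau$ contribute at most $\mathbb E[\hat v(A)]$.
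- Items outside the tail with $v_j>\tau$ contribute at most $4\sum_jR_j$. This follows from Lemma 4.2(b), because $j\in A$ with probability $q_j$.
- For each remaining item $j$, both $E_j$ and $E_k$ hold for some $k\ne j$ with $v_k\ge v_j$. By independence across items, these contribute at most
$$\sum_j\sum_{k\ne j}\mathbb E\big[\mathbf 1_{E_j}\,v_j\Pr[E_k\text{ and }v_k\ge v_j\mid v_j]\big]\le\sum_jt_j\sum_kR_k\le\tfrac12\sum_kR_k.$$

Thus $\mathbb E[\delta]\le\mathbb E[\hat v(A)]+4.5\sum_jR_j$. Substitute this into (5) and sum over the buyers. ∎

### 4.2 Core

We first show that the surplus from low-value items is concentrated enough to support a fee.

**Lemma 4.4.** *Fix a rationed item pricing and a history $h$. If $\Pr[u(\hat v_i,h)\le a]\ge0.71$, then $\mathbb E[u(\hat v_i,h)]\le2a+\tau_i$.*

*Proof.* For a vector $x$ of buyer $i$'s signals, let $f_x(S)$ be the surplus of $\hat v_i$ when it may request only subsets of $S$. Then $f_x(M)=u(\hat v_i,h)$.

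The function $f_x$ is monotone, and $f_x(S)$ depends only on the signals of items in $S$. It is subadditive: a request inside $S\cup S'$ splits into disjoint requests inside $S$ and $S'$, and both the price and the delivered set split accordingly. Also, $f_x(\{j\})\le\tau_i$.

Apply Theorem 2.4 to $\mathcal A=\{y:f_y(M)\le a\}$. Given $x$, partition $M$ into a set on which $x$ agrees with some $y\in\mathcal A$, a set on which it agrees with some $y'\in\mathcal A$, and $d(x)$ other items. The properties above give
$$f_x(M)\le2a+\tau_id(x).$$
By Jensen's inequality, $\mathbb E[d(x)]\le2\log_2(1/0.71)<1$. ∎

**Proposition 4.5.** $\mathrm{Core}\le41.6\,\mathrm{TRev}+12.02\,R$.

*Proof.* Take $\epsilon=1/601$ in Section 3.2, so that $(1-\epsilon)/6=1/6.01$. Given $(\mu,p)$, let $a_i(h)$ be the least $a$ with $\Pr[u(\hat v_i,h)\le a]\ge0.71$, and set $e_i(h)=0.999\,a_i(h)$.

This is a fee rule. Each of the finitely many values $u(\hat v_i,h)$ is continuous in $(\mu,p)$, and changing all values by at most $\gamma$ changes a quantile by at most $\gamma$. Let the mechanism be the one given by Proposition 3.5, and let $F$ be its expected revenue from fees. Then $F+\Pi\le\mathrm{TRev}$.

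Buyer $i$'s valuation is independent of $h_i$. So, given $h_i$, with probability at least $0.29$ we have
$$u(v_i,h_i)\ge u(\hat v_i,h_i)\ge a_i(h_i).$$
In that case, if $a_i(h_i)>0$, she strictly prefers to pay the fee. Hence $F\ge0.999\cdot0.29\sum_i\mathbb E[a_i(h_i)]$. Lemma 4.4 now gives
$$\sum_i\mathbb E[u(\hat v_i,h_i)]\le6.91\,F+\sum_i\tau_i.$$

Apply (2) to an independent copy of the ex-ante feasible family $(\hat v_i,A_i)$. With Lemma 4.2(a), this yields
$$\mathrm{Core}\le6.01\,(6.91\,F+\Pi+2R)\le41.6\,\mathrm{TRev}+12.02\,R.\qquad∎$$

### 4.3 Tail

As in [RW15], we count a sale only when the buyer can afford nothing else.

**Proposition 4.6.** $R\le\frac83\,\mathrm{SRev}$.

*Proof.* Ignore pairs with $R_{ij}=0$. For every other pair, let $r_{ij}$ attain $R_{ij}$. Mark the pair independently with probability $\min\{1,t_{ij}/\Pr[v_{ij}\ge r_{ij}]\}$. Offer item $j$ to buyer $i$ at price $r_{ij}$ if the pair is marked and the item is unsold.

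Let $G_{ij}$ be the event that the pair is marked and $v_{ij}\ge r_{ij}$. These events are independent. They satisfy $\Pr[G_{ij}]\le t_{ij}$ and $r_{ij}\Pr[G_{ij}]=R_{ij}$.

By subadditivity, a buyer never buys an item priced above its value on its own. So buyer $i$ buys $j$ only if $G_{ij}$ holds. Conversely, she buys $j$ whenever $G_{ij}$ holds and no other $G_{ik}$ or $G_{i'j}$ does. By (3), the expected revenue is at least $(1-\frac12)(1-\frac14)R$. Some fixed choice of marks does at least as well. ∎

*Proof of Theorem 4.1.* Lemma 4.3 and Proposition 4.5 give $\mathrm{Rev}\le49.92\,\mathrm{TRev}+25.83\,R$. Proposition 4.6 bounds the last term by $70\,\mathrm{SRev}$. ∎

## 5 Secret Item Prices

We now remove the scores and let the buyers' bids take their place.

**Definition 5.1.** In a *secret item pricing*, the seller draws a price vector $P\in\mathbb R_{\ge0}^M$ from a public distribution $\nu$ and keeps it hidden. Each buyer sees the earlier bids and chooses a vector $b$ from a finite grid $\{0,\eta,\dots,L\eta\}^M$. She pays $\sum_jb_j$ and receives every unsold item $j$ with $b_j>P_j$. An entry fee, if there is one, is charged when $b\ne0$.

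Histories are now sequences of bid vectors, $u(w,h)$ is the best surplus over bid vectors before any fee, and $\Pi$ is the expected sum of all bids. The proof of Lemma 2.3 applies unchanged, so these mechanisms are DSIC.

**Theorem 5.2.** *Theorems 3.1 and 4.1 hold with secret item pricings in place of rationed item pricings.*

We need the following counterpart of Proposition 3.5.

**Proposition 5.3.** *Fix $\eta>0$, and choose $L$ with $L\eta\ge V+\eta$, where $V$ exceeds every possible value. For any distribution of the arrival order and any fees that depend continuously on $\nu$, there are $\nu$ and a tie-breaking rule such that*
$$\sum_i\mathbb E[u(w_i,h_i)]+\Pi\ \ge\ \frac16\sum_i\mathbb E[w_i(A_i)]-\eta m$$
*for every ex-ante feasible family drawn independently of the run.*

*Proof.* A bidding profile $\sigma$ induces a distribution $\nu(\sigma)$ of the vector $W$ of highest bids. Map $\sigma$ to the set of profiles that are optimal, for every buyer, valuation and history, against secret prices drawn from $\nu(\sigma)$. As before, Kakutani's theorem gives a fixed point. Take $\nu=\nu(\sigma)$ and break ties according to $\sigma$.

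Then $P$ and $W$ are independent with distribution $\nu$. Nobody bids $V$ or more on an item, so $\nu$ is supported on vectors with all coordinates below $V$.

Consider the following bid for $w_i$. Draw a fresh $X\sim\nu$, bid $X_j+\eta$ on each $j\in A_i$, and bid zero elsewhere. This bid lies on the grid. An item with $W_j\le P_j$ is unsold at every history of the run. The bid therefore wins at least
$$\{j\in A_i:X_j\ge P_j\ge W_j\}.$$
By Lemma 3.3, its expected value is at least $\mathbb E[w_i(A_i)]/6$.

By ex-ante feasibility, the expected costs of these bids sum to at most $\sum_j(\mathbb E[W_j]+\eta)$. All bids are paid, so this is at most $\Pi+\eta m$. ∎

*Proof of Theorem 5.2.* For welfare, choose $\eta$ with $\eta m\le\epsilon\,\mathrm{OPT}/2$ and repeat Section 3.3.

For revenue, the rationed mechanism enters only through Lemma 4.4 and Proposition 4.5. In Lemma 4.4, let $f_x(S)$ be the best surplus from bids supported on $S$. A zero bid never wins, and whether $j$ is won depends on the buyer's bid only through $b_j$. So $f_x$ has the same properties as before, and the lemma holds.

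Proposition 4.5 is trivial if $\mathrm{Core}=0$. Otherwise choose $\eta$ with $\eta m\le(1/6-1/6.01)\,\mathrm{Core}$, and use Proposition 5.3 in place of (2). ∎
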